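# Many-Party Fair Coin Flipping in Nearly Linear Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $n$-party, $r$-round coin flipping with guaranteed output when all but one party may be corrupted. For many parties, the best known bias has been the $O(n/\sqrt r)$ of the 1985 majority protocol. Under standard cryptographic assumptions we give, for every fixed $\varepsilon>0$, a polynomial-time protocol with bias $O(n^{1/2+\varepsilon}\log^3 r/\sqrt r)$. With running time quasi-polynomial in $n$, the bias is $O(\sqrt{n/r}\,\log^6 r)$. The exponent $1/2$ is optimal, because small constant bias requires $\Omega(n)$ rounds. The round complexity of the problem is therefore essentially linear in $n$, where the previous upper bound was quadratic.

## 1 Introduction

Lotteries and leader elections need a random bit that no participant controls. Cryptography stops a participant from lying about its share of that bit. It does not stop the participant from walking away after seeing how the bit is about to land. If the others must produce an output regardless, each such abort moves the outcome a little. The majority protocol of Awerbuch et al. (1985) and Cleve (1986) spreads the outcome over $r$ coins, so that one abort is worth about $1/\sqrt r$ and $n-1$ aborts are worth $n/\sqrt r$. Must the gains from many aborts add up?

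We show that they need not. Our main result (Theorem 1) is a protocol in which all aborts together are worth about $\sqrt{n/r}$, against any number of corruptions. It achieves small constant bias in $n^{1+\varepsilon}$ rounds. Proposition 2 shows that $\Omega(n)$ rounds are necessary, so the exponent of $n$ cannot be improved.

The protocol runs a random walk whose steps are revealed gradually. A coalition that lacks party $h$ learns each step through noise that is specific to $h$. When it acts on what it has learned, its aborts become correlated with that noise. Each party can then form an estimate of the coalition's gain that is unbiased if this party is the honest one. Parties with large cumulative estimates receive more *seats* in later steps, which protects them better. We show that the total number of seats stays bounded, and this caps the honest party's cumulative estimate at about $\sqrt n$ steps of the walk.

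The difficulty is that the data needed for one party's estimate also reach every coalition containing that party, and create new ways to cheat. We close this loop with a heavy-tailed noise distribution (Lemma 1) satisfying two unbiasedness conditions that no finite-variance distribution can satisfy together.

**Related literature.** Cleve (1986) proved that bias $\Omega(1/r)$ is unavoidable without an honest majority. Moran, Naor and Segev (2016) attained this bound for two parties, and Haitner and Tsfadia (2017) nearly attained it for three. Beimel, Omri and Orlov (2015) and Alon and Omri (2016) treat a constant number of parties, of which fewer than two thirds and three quarters, respectively, are corrupted. When a constant fraction of parties is honest, bias close to $1/\sqrt r$ is known (Beimel et al., 2015; Cohen et al., 2018). Delay functions avoid Cleve's bound altogether (Ball et al., 2026), but we make no timing assumption.

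The closest papers allow any number of corruptions. Buchbinder et al. (2017) beat the majority protocol for $n\le\frac12\log\log r$. They name the optimal multiparty bias as the main open question in the area, and note that majority remains the best protocol for larger $n$. Beimel, Haitner, Makriyannis and Omri (2018) prove a lower bound $\widetilde\Omega(1/\sqrt r)$ when $n\ge r^{\Omega(1)}$, which leaves a gap of a factor $n$. We determine the exponent of $n$ in that gap.

Several ideas come from earlier work. Noisy backup values go back to Moran et al. (2016) and Haitner and Tsfadia (2017). Beimel et al. (2018) observed that an attacker's decisions can depend on the identity of the honest party, and used differential privacy to limit this dependence. We exploit it on the protocol's side. Our estimates resemble the scores of fingerprinting codes (Tardos, 2008), and seats are allocated by exponential weights (Littlestone and Warmuth, 1994). Lemma 1 combines the information structure of Rubinstein's (1989) electronic mail game with the growing stakes of the two-envelope paradox (Broome, 1995). The lower bound adapts the random-termination technique of Haitner (2013) and Berman, Haitner and Tsfadia (2020).

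## 2 Model

**Parties and timing.** There are $n\ge2$ parties, who communicate in $r\ge 3$ synchronous rounds and have a broadcast channel. Both $n$ and $r$ are polynomial in a security parameter $\kappa$, and *efficient* means polynomial time in $\kappa$. In a coin-flipping protocol every party outputs a bit. Up to negligible error, all honest parties output the same bit, and this bit is uniform when everyone is honest.

**Adversary.** An efficient, non-uniform adversary corrupts up to $n-1$ parties at the outset and directs them arbitrarily. It is *rushing*: it sees the honest messages of a round before sending its own. It is *fail-stop* if its only deviation is to silence parties permanently. The protocol has *bias* at most $\epsilon$ if, against every adversary, the honest output equals 1 with probability within $\epsilon+\mathrm{negl}(\kappa)$ of $1/2$.

**Assumption 1.** Digital signatures exist. For some constant $R_0$, every efficient randomized functionality can be securely computed in $R_0$ rounds with identifiable abort, against any number of corruptions.

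Two comments on the assumption are useful.

- **Meaning.** Identifiable abort emulates a *dealer* who first gives the corrupted parties their outputs. The adversary then either releases the honest parties' outputs, or withholds them and names a corrupted party to everyone.
- **Strength.** Ciampi et al. (2022) obtain $R_0=4$ in the plain model from standard polynomial-time assumptions. Beimel et al. (2015) and Buchbinder et al. (2017) also rely on constant-round secure computation. Given the dealer, our analysis holds against unbounded fail-stop adversaries.

## 3 One step of the walk

This section describes one step, run by $N\le M$ seats. All proofs are in Appendix A. We work with real numbers and treat rounding at the end of the proof of Theorem 1.

**Parameters.** Fix an integer $d\ge1$ and large absolute constants $C_1,C_2$. Set
$$M=4n,\qquad L=\ln r,\qquad \lambda=\lceil M^{1/(2d)}\rceil,\qquad \rho_l=\lambda^{-l},\qquad \theta=\frac1{2d\lambda^2},$$
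$$B=C_1d^2\lambda^2\sqrt{ML},\qquad \eta=\frac1{C_2BL},\qquad \operatorname{cl}(y)=\max\{-B,\min\{B,y\}\}.$$
We assume $B\le\sqrt r$, since Theorem 1 is otherwise trivial. The letter $C$ denotes absolute constants that do not depend on $C_1$ or $C_2$.

**Noise.** The following distribution is the source of the improvement.

**Lemma 1.** *There are random variables $g,\alpha,\beta$ and labels $I,J$, with $\beta$ a function of $I$ and $\alpha$ a function of $J$, such that:*

1. *$g$ is standard normal and independent of $I$.*
2. *Given $(g,I)$, the variable $\alpha$ has mean $g$ and takes at most three values, each with probability at least $1/20$.*
3. *$g+\beta=W+W^\circ$. Given $J$, the variable $W$ has mean zero and takes at most two values, each with probability at least $1/5$. Given $(J,W)$, the variable $W^\circ$ is symmetric.*
4. *Both $\alpha$ and $g+\beta$ are symmetric, and exceed $x$ in absolute value with probability at most $C/x^2$.*

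Conditioning on $(g,I)$ suggests that $\mathbb E[\alpha(g+\beta)]=1$, while conditioning on $J$ suggests that it is $0$. The product is not integrable, so there is no contradiction. The tails are nonetheless light enough that truncated variances grow only logarithmically.

**The dealer.** Let $\mathcal S$ be the set of $s\in\{0,\dots,d\}^N$ with at most $d$ nonzero entries. Write $|s|$ for the size of the support of $s$, and let $\pi_s=\prod_{j\in\operatorname{supp}s}\rho_{s_j}$. Write $s'\sqsupseteq s$ if $s'$ agrees with $s$ on $\operatorname{supp}s$. If $s_v=0$, then $s+(v,m)$ is $s$ with entry $v$ set to $m$. The vector $\delta_0\in\mathbb R^{\mathcal S}$ is the unit vector at the zero index.

The dealer samples independent standard normals $(\xi_s)_{s\in\mathcal S}$. The intended value of the step is $X=\xi_0$. The dealer distributes two kinds of data.

1. For each $s$, it splits
$$Q_s=\sum_{s'\sqsupseteq s}\pi_{s'}\xi_{s'}$$
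into $N$ secret shares, one per seat, all of which are needed to recover $Q_s$.

2. For each ordered pair of seats $v\ne j$ and each $s$ with $s_v\neq0$, it draws an independent copy $(g,\alpha,\beta)^{vj}_s$ from Lemma 1. Put
$$\sigma^{vj}_s=\begin{cases}1&\text{if }s_j\ne0,\\ \rho_{s_v}&\text{if }s_j=0.\end{cases}$$
Seat $v$ receives $\beta^{vj}_s$ and the table entry $\Theta^v_s=\xi_s+\sum_{j\ne v}\sigma^{vj}_sg^{vj}_s$. Seat $j$ receives $\alpha^{vj}_s$. The number $g^{vj}_s$ is split into two secret shares, held by $v$ and $j$.

**Rounds.** In round $l=0,\dots,d$, seat $j$ broadcasts its shares of those $Q_s$ with $s_j=l$. In round $d+1$, seat $j$ broadcasts its shares of all the $g^{vj}_s$. In round $d+2$, every seat broadcasts its remaining data.

Let $\tau_j\in\{0,\dots,d+1\}$ be the round in which seat $j$ falls silent, with $\tau_j=\infty$ if it speaks through round $d+1$. Let $A=\{j:\tau_j<\infty\}$ and $a=|A|$, and let $a_l$ count the seats with $\tau_j=l$.

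**The outcome.** The step becomes *void* in the first round $l\le d$, if any, with $a_l\rho_l^2>\theta$. In particular, any abort in round 0 voids it. Let $f^{-1}=\delta_0$. For $0\le l\le d$, let $f^l=0$ if the step is void by round $l$, and otherwise let
$$f^l_s=\pi_s\prod_{j\in\operatorname{supp}s}\mathbf 1\{\tau_j\le\min(l,s_j)\}.$$
The outcome of the step is $Z=\operatorname{cl}(\langle\xi,f^d\rangle)$. Everyone can compute it. If the step is not void, inclusion–exclusion gives
$$\langle\xi,f^d\rangle=\sum_{s:\ s_j<\tau_j\ \forall j}(-1)^{|s|}Q_s,$$
and all shares of these $Q_s$ have been broadcast.

**Estimates.** For $0\le l<d$, let $b^l$ be $f^l-f^{l-1}$ with the coordinates $|s|=d$ set to zero. For a seat $v\notin A$, the vector $b^l$ is supported on indices with $s_v=0$. Define its shifted copy $c^{v,l}$ by
$$c^{v,l}_{s+(v,l+1)}=b^l_s/\rho_{l+1}\qquad(s_v=0,\ |s|<d),$$
with all other coordinates zero. Let $u^{v,l}=b^l-c^{v,l}$, and let $b,c^v,u^v$ denote the sums over $l<d$. The *estimate* of seat $v$ is
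$$y_v=\sum_{s:\,s_v\ne0}c^v_s\Big(\xi_s+\sum_{j\in A}\sigma^{vj}_s(g+\beta)^{vj}_s\Big)+\sum_{j\in A}\ \sum_{s:\,s_j\ne0}\frac{u^v_s}{\sigma^{jv}_s}\,\alpha^{jv}_s. \tag{1}$$
The bracket equals $\Theta^v_s-\sum_{j\notin A\cup\{v\}}\sigma^{vj}_sg^{vj}_s+\sum_{j\in A}\sigma^{vj}_s\beta^{vj}_s$. Hence $y_v$ is fixed and known to $v$ after round $d+1$, and it is public once $v$ speaks in round $d+2$. The two *credits* of seat $v$ are
$$x_v^\pm=\pm\operatorname{cl}(y_v)+10^3\,\frac{\operatorname{cl}(y_v)^2}{B}+\frac{aB}{M}.$$
If the call to the dealer is itself aborted, the step ends with $Z=0$, $A=\emptyset$ and zero credits.

Two examples show the roles of the two sums in (1). In both, $h$ is the only honest seat.

**Example 1 (An early abort).** Suppose only seat $j$ aborts, in round 0. Then $Z=0$, so the adversary has erased $X$, and
$$y_v=-\lambda\xi_{(v,1)}-(g+\beta)^{vj}_{(v,1)}.$$
At that point the adversary has seen $X$ and $\xi_{(h,1)}$ only through the combination $X+\xi_{(h,1)}/\lambda$. So $y_h$ has the same conditional mean as the adversary's gain $-X$. ◇

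**Example 2 (A later abort).** Suppose only seat $j$ aborts, in a round $l<d$, without voiding the step. Before clipping, the outcome moves by $\sum_{m\ge l}\rho_m\xi_{(j,m)}$. The adversary holds $j$'s table, and so sees $\xi_{(j,m)}+\rho_mg^{jh}_{(j,m)}$. The second sum in (1) accounts for this leak through $\alpha^{jh}_{(j,m)}$, which is unbiased for $g^{jh}_{(j,m)}$. If instead $j$ were the honest seat, the adversary would hold this $\alpha$. By Lemma 1(3), that would not let it bias the noise in $j$'s estimate. ◇

**Proposition 1 (One step).**

1. *Always $|Z|\le B$, $|x_v^\pm|\le1002B$ and $x_v^++x_v^-\ge0$. If nobody aborts, then $Z=\operatorname{cl}(X)$ and all credits are zero.*
2. *If seat $h$ is honest and an unbounded fail-stop adversary controls all other seats, then $\mathbb E[x_h^\pm\mp Z]\ge-r^{-4}$.*
3. *Fix $\gamma^+,\gamma^-\in[0,1]^N$. With probability at least $1-r^{-4}$ over the dealer's sample, every abort pattern $\tau$ satisfies*
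$$\sum_{\pm}\sum_{v\notin A}\gamma_v^\pm\big(e^{\eta x_v^\pm}-1\big)\le a/3 .$$

Part 2 says that an honest seat is credited in full for any drift the adversary induces. Part 3 says that the total cost of all credits is proportional to the number of aborts.

## 4 Bias of the protocol

**The protocol.** Let $T=\lfloor r/(R_0+d+3)\rfloor$, and let $H$ be the largest integer with $500H^2\lceil\log_2r\rceil\le T$. The parties keep a public position $S$ and public accounts $U_i^\pm$, all initially zero. They repeat the following at most $T$ times.

1. Each remaining party $i$ has *wealth* $w_i=e^{\eta U_i^+}+e^{\eta U_i^-}$. A fixed rule gives it an integer number $k_i\in[w_i,2w_i]$ of seats.
2. If $|S|\ge H$ or $\sum_ik_i>M$, stop.
3. Run one step. A party that falls silent in one seat is treated as silent in all its seats from that round on. Any party that falls silent or aborts the dealer is removed.
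4. Add $Z$ to $S$. For each remaining party $i$, add to $U_i^\pm$ the average of $x_v^\pm$ over its seats.

The output is 1 if the final position $S$ is positive, and 0 otherwise.

**Theorem 1.** *Suppose Assumption 1 holds and $(nd)^d$ is polynomial in $\kappa$. There is an efficient $n$-party, $r$-round coin-flipping protocol whose bias against up to $n-1$ corruptions is*
$$O\Big(d^3\,n^{1/d}\,\log^3 r\cdot\sqrt{n/r}\Big).$$
*The implied constant depends only on $R_0$.*

**Intuition for Theorem 1.** An aborting seat forfeits wealth at least $1/2$, and the resulting credits raise the wealth of the others by at most $1/3$. Total wealth therefore does not grow, and no account exceeds about $(\ln M)/\eta\approx\sqrt n$. The honest party's accounts dominate $\pm S$ in expectation, so $|\mathbb ES|$ is at most about $\sqrt n$. The walk stops at $\pm H\approx\pm\sqrt r$, and the bias is the ratio of the two.

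Taking $d=\lceil1/\varepsilon\rceil$ and $d=\lceil\log_2n\rceil$ gives the following.

**Corollary 1.** *Under Assumption 1:*

1. *For every fixed $\varepsilon>0$ and all polynomial $n$ and $r$, bias $O(n^{1/2+\varepsilon}\log^3r/\sqrt r)$ is achievable efficiently.*
2. *If $n^{\log n}$ is polynomial in $\kappa$, bias $O(\sqrt{n/r}\,\log^6r)$ is achievable efficiently.*

## 5 The exponent is optimal

The next result calibrates Theorem 1. It needs no cryptographic assumption.

**Proposition 2.** *There is an absolute constant $c_0>0$ such that no efficient $n$-party coin-flipping protocol with $r\le c_0n$ rounds has bias below $1/20$ against $n-1$ corruptions.*

It follows that no bound of the form $n^{p}\operatorname{polylog}(r)/\sqrt r$ with $p<1/2$ can hold for all $n$ and $r$. Together with Corollary 1, this determines the number of rounds needed for small constant bias. It lies between $\Omega(n)$ and $O(n^{1+\varepsilon})$ for every $\varepsilon>0$, and it is $n$ up to logarithmic factors in the regime of Corollary 1(2).

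## 6 Concluding Remarks

The gains from many aborts grow like the square root of the number of parties, because an adversary that gains more reveals which party is honest. By Proposition 2 and the bound of Beimel et al. (2018), neither exponent in $\sqrt{n/r}$ can be improved in general. We do not prove a matching lower bound at every pair $(n,r)$, and for very few parties smaller bias is known. We also leave open whether the factor $n^\varepsilon$ can be removed in polynomial time.

## Appendix A: Omitted proofs

Section A.1 proves four lemmas. Sections A.2, A.3 and A.4 prove Proposition 1, Theorem 1 and Proposition 2. Since $B\le\sqrt r$, each of $M$, $\lambda$ and $d+2$ is at most $r$. In particular, at most $(N(d+2))^a\le r^{2a}$ abort patterns have $|A|=a$.

### A.1 Preliminary lemmas

**Proof of Lemma 1.** Let $\mathbb P(K=k)=\frac34\,4^{-k}$ for $k\ge0$, and let $\zeta$ be an independent standard normal. Put
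$$J=(\lfloor K/2\rfloor,\zeta),\qquad \alpha=\tfrac43(-4)^{\lfloor K/2\rfloor}\zeta,\qquad W=(-4)^{\lceil K/2\rceil}\zeta .$$
Independently, draw a standard normal $g'$, and a pair $I'$ from the law of $(\lceil K/2\rceil,\zeta)$ given $K\ge1$. Define
$$(g,I)=\begin{cases}(\zeta,\ I')&\text{if }K=0,\\ \big(g',\ (\lceil K/2\rceil,\zeta)\big)&\text{if }K\ge1.\end{cases}$$
Finally, let $\beta=(-4)^iz$ when $I=(i,z)$.

*Part 1.* In both cases $(g,I)$ has the same product law, with $g$ standard normal. This also shows that the event $\{K=0\}$ is independent of $(g,I)$.

*Part 2.* Given $g$ and $I=(i,z)$, the index $K$ equals $0$, $2i-1$ or $2i$, with probabilities $\frac34$, $\frac15$ and $\frac1{20}$. The corresponding values of $\alpha$ are $\frac43g$, $\frac43(-4)^{i-1}z$ and $\frac43(-4)^iz$. Their mean is $g$.

*Part 3.* We have $g+\beta=W+W^\circ$, where $W^\circ=\beta$ if $K=0$ and $W^\circ=g'$ otherwise. In both cases $W^\circ$ is symmetric given $(K,\zeta)$. Given $J=(i,z)$, the variable $W$ equals $(-4)^iz$ with probability $\frac45$ and $(-4)^{i+1}z$ with probability $\frac15$. Its mean is zero.

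*Part 4.* Symmetry is clear. The tail bounds follow from $|\alpha|,|W|\le2^{K+1}|\zeta|$ and $\mathbb P(2^K\ge x)\le x^{-2}$, and from the same bounds for $I'$. ∎

**Lemma 2 (Clipping).** *Let $y=z+z^\circ$, where $z^\circ$ is symmetric given $z$. If $|\mathbb Ez|\le B$ and $\mathbb Ez^4\le30(\mathbb Ez^2)^2<\infty$, then*
$$|\mathbb E\operatorname{cl}(y)-\mathbb Ez|\le10^3\,\mathbb E[\operatorname{cl}(y)^2]/B.$$

**Proof.** Let $\nu=\mathbb Ez^2$. By the Paley–Zygmund inequality, $\mathbb P(z^2\ge\nu/2)\ge1/120$. Hence $\mathbb E[\operatorname{cl}(z)^2]\ge\min(\nu,B^2)/240$. Since $|z-\operatorname{cl}(z)|\le z^2/(4B)$ and $|\mathbb Ez|\le B$,
$$|\mathbb E\operatorname{cl}(z)-\mathbb Ez|\le\min\{\nu/(4B),\,2B\}\le480\,\mathbb E[\operatorname{cl}(z)^2]/B .$$
One of $|z\pm z^\circ|$ is at least $|z|$, so $\mathbb E[\operatorname{cl}(z)^2]\le2\,\mathbb E[\operatorname{cl}(y)^2]$. The average of $\operatorname{cl}(z\pm z^\circ)$ equals $\operatorname{cl}(z)$ unless one of $|z\pm z^\circ|$ exceeds $B$. Therefore
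$$|\mathbb E\operatorname{cl}(y)-\mathbb E\operatorname{cl}(z)|\le4B\,\mathbb P(|y|>B)\le4\,\mathbb E[\operatorname{cl}(y)^2]/B.$$
The constants add up to 964. ∎

**Lemma 3 (Norms).** *For every abort pattern, every $v\notin A$ and every $0\le l\le d$:*

1. *$\|f^l\|^2\le4/3$ and $\sum_{|s|=d}(f^l_s)^2\le1/M$.*
2. *$\|f^l-f^{l-1}\|^2\le3d\lambda^2a_l\rho_l^2$.*
3. *The squares of the coefficients in (1) sum to at most $Cd^2\lambda^4a$. For $l<d$, the same bound holds for $\|u^{v,l}\|^2+\sum_{j\ne v}\sum_{s:s_j\ne0}(u^{v,l}_s/\sigma^{jv}_s)^2$.*

**Proof.** *Part 1.* Suppose the step is not void by round $l$. Then $a_0=0$ and, since $\lambda\ge2$,
$$\mu:=\sum_{j:\tau_j\le l}\ \sum_{m=\tau_j}^d\rho_m^2\le\tfrac43\,d\theta\le\lambda^{-2}\le\tfrac14 .$$
The coordinates of $f^l$ with $|s|=k$ have total square at most $\mu^k$. Both claims follow, using $\lambda^{2d}\ge M$.

*Part 2.* If the step was already void, the difference is zero. If it becomes void in round $l$, the difference is $-f^{l-1}$, whose squared norm is at most $\frac43\le\frac43a_l\rho_l^2/\theta$. Otherwise the difference is the restriction of $f^l$ to indices whose support contains some $j$ with $\tau_j=l$. Each such $j$ contributes at most $\|f^l\|^2\sum_{m\ge l}\rho_m^2\le\frac{16}9\rho_l^2$.

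*Part 3.* By the case analysis above, each $b^l$ is, up to sign, a restriction of $f^l$ or $f^{l-1}$. By telescoping, $b$ is either $-\delta_0$ or a restriction of $f^{d-1}$.

The vectors $c^{v,l}$ have disjoint supports, and part 2 gives $\|c^{v,l}\|^2\le3d\lambda^4a_l$. So $\|c^v\|^2\le3d\lambda^4a$. Since $\sum_{j\in A}(\sigma^{vj}_s)^2\le d+a\rho_{s_v}^2$,
$$\sum_{j\in A}\sum_s(\sigma^{vj}_sc^v_s)^2\le d\|c^v\|^2+a\sum_{l<d}\|b^l\|^2\le Cd^2\lambda^4a .$$

For the second sum in (1), note that $b$ and $c^v$ have disjoint supports. On the support of $c^v$ we have $\sigma^{jv}_s=1$, and each $s$ is counted at most $d$ times. This contributes at most $d\|c^v\|^2$. On the support of $b$ we have $\sigma^{jv}_s=\rho_{s_j}$. If $f^l_s\ne0$, then $f^l_s/\rho_{s_j}$ is the coordinate of $f^l$ at the index obtained by setting $s_j$ to zero. Hence
$$\sum_{s:s_j\ne0}(f^l_s/\rho_{s_j})^2\le d\|f^l\|^2\le\tfrac43d$$
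for each $j\in A$, which contributes at most $\frac43da$. The same estimates, together with part 2, apply to $u^{v,l}$. ∎

Now fix an honest seat $h$. In each secret sharing that involves $h$, regard the other seats' shares as independent uniform masks. For $-1\le l<d$, let $\mathcal F_l$ be generated by:

- the adversary's coins, the masks, and all noise variables of pairs not containing $h$;
- the labels $J^{hj}_s$ and $I^{jh}_s$;
- the observations $O^j_s=\xi_s+\sigma^{jh}_sg^{jh}_s$, for $j\ne h$ and $s_j\ne0$;
- the values $Q_s$ with $s_h\le l$.

The adversary's view after hearing $h$ in round $l$ is $\mathcal F_l$-measurable, and hence so is $u^{h,l}$. Its view during the call to the dealer is $\mathcal F_{-1}$-measurable, and $\mathcal F_{-1}$ is independent of $X$. If that call is aborted, we set $u^{h,l}=0$.

**Lemma 4 (What the adversary cannot see).** *For $0\le l<d$, let*
$$D_l=\langle\xi,u^{h,l}\rangle-\sum_{j\ne h}\ \sum_{s:\,s_j\ne0}\frac{u^{h,l}_s}{\sigma^{jh}_s}\,g^{jh}_s .$$
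*Given $\mathcal F_l$, the variable $D_l$ is centered normal with variance at most $Cd^2\lambda^4M$.*

**Proof.** The vector $u=u^{h,l}$ is $\mathcal F_l$-measurable and takes finitely many values. So it suffices to show that, for each fixed value of $u$, the variable $D_l$ is independent of $\mathcal F_l$.

By Lemma 1(1), the Gaussian family $(\xi_s,g^{jh}_s)$ is independent of the generators in the first two items. It remains to check covariances. First, $\operatorname{Cov}(D_l,O^j_s)=u_s-u_s=0$. Second, fix $s$ with $s_h\le l$. For $t\in\mathcal S$ with $t_h=0$ and $|t|<d$, write $t^+=t+(h,l+1)$. Then
$$\operatorname{Cov}(D_l,Q_s)=\sum_t b^l_t\Big(\pi_t\mathbf 1\{t\sqsupseteq s\}-\frac{\pi_{t^+}}{\rho_{l+1}}\mathbf 1\{t^+\sqsupseteq s\}\Big).$$
We have $\pi_{t^+}=\rho_{l+1}\pi_t$. If $s_h=0$, the two indicators agree. If $1\le s_h\le l$, both vanish. So the covariance is zero. The variance bound is Lemma 3(3). ∎

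### A.2 Proposition 1

Part 1 is immediate from the definitions.

**Proof of part 2.** Let $\mathcal G$ be generated by $\mathcal F_{-1}$, by $\xi$, and by all the $g^{jh}_s$. The adversary's view through round $d+1$ is $\mathcal G$-measurable. So are $\tau$, $Z$ and the $D_l$. In Steps 1 and 2 we suppose that the dealer was not aborted.

*Step 1: the conditional law of the estimate.* Substitute $g+\beta=W+W^\circ$ in (1), and write $y_h=z+z^\circ$, where $z^\circ$ collects the $W^\circ$ terms. By Lemma 1, given $\mathcal G$:

- the variables $W^{hj}_s$ and $\alpha^{jh}_s$ are independent, with means $0$ and $g^{jh}_s$;
- each of their atoms has probability at least $1/20$;
- $z^\circ$ is symmetric given $z$.

If $u^h_s\ne0$ and $j\in\operatorname{supp}s\setminus\{h\}$, then $j\in A$. Hence
$$m:=\mathbb E[z\mid\mathcal G]=\langle\xi,c^h\rangle+\sum_{j\ne h}\sum_{s:\,s_j\ne0}\frac{u^h_s}{\sigma^{jh}_s}g^{jh}_s=\langle\xi,b\rangle-\sum_{l<d}D_l .$$
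A centered variable whose atoms all have probability at least $1/20$ has fourth moment at most 20 times its squared variance. This property is preserved by independent sums. By Minkowski's inequality,
$$\mathbb E[z^4\mid\mathcal G]\le(1+\sqrt{20})^2\,\mathbb E[z^2\mid\mathcal G]^2\le30\,\mathbb E[z^2\mid\mathcal G]^2 .$$
So Lemma 2 applies conditionally on $\mathcal G$ whenever $|m|\le B$.

*Step 2: a likely event.* Let $e=f^d-\delta_0-b$, so that
$$\langle\xi,f^d\rangle=X+m+\sum_{l<d}D_l+\langle\xi,e\rangle. \tag{2}$$
The vector $e$ is $f^d-f^{d-1}$ plus the part of $f^{d-1}$ with $|s|=d$. It is zero when $a=0$. By Lemma 3, $\|e\|^2\le Cd\lambda^2a/M$.

Let $\mathcal E\in\mathcal G$ be the event that both of the following hold:

- $|\langle\xi,\varphi\rangle|\le6\|\varphi\|\sqrt{(a+1)L}$, for every abort pattern and each $\varphi\in\{f^d,b,e\}$;
- $|D_l|\le Cd\lambda^2\sqrt{ML}$ for every $l<d$.

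A union bound over patterns and Lemma 4 give $\mathbb P(\mathcal E^c)\le r^{-14}$. If $C_1$ is large, then on $\mathcal E$,
$$|\langle\xi,f^d\rangle|\le B,\qquad |m|\le B,\qquad |\langle\xi,e\rangle|\le aB/M .$$

*Step 3: taking expectations.* Define
$$\Xi=Z-X\,\mathbf 1\{\text{dealer not aborted}\}-\sum_{l<d}D_l-\mathbb E[\operatorname{cl}(y_h)\mid\mathcal G],$$
with $y_h=0$ if the dealer was aborted, in which case $\Xi=0$. The second and third terms have mean zero, so $\mathbb E\Xi=\mathbb EZ-\mathbb E\operatorname{cl}(y_h)$. On $\mathcal E$, equation (2) and Lemma 2 give
$$|\Xi|\le aB/M+10^3\,\mathbb E[\operatorname{cl}(y_h)^2\mid\mathcal G]/B .$$
Always $|\Xi|\le2B+|X|+\sum_l|D_l|$, and this has $L^2$ norm at most $3B$. By Cauchy–Schwarz, $\mathbb E[|\Xi|\mathbf 1_{\mathcal E^c}]\le3Br^{-7}\le r^{-4}$. Therefore
$$|\mathbb EZ-\mathbb E\operatorname{cl}(y_h)|\le\mathbb E\big[10^3\operatorname{cl}(y_h)^2/B+aB/M\big]+r^{-4},$$
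which is the claim. ∎

**Proof of part 3.** If $a=0$, all credits vanish. Fix a deterministic pattern with $a\ge1$.

For $v\notin A$, the estimate $y_v$ involves only those $\xi_s$ with $v\in\operatorname{supp}s\subseteq A\cup\{v\}$, and only noise of the pairs $(v,j)$ and $(j,v)$ with $j\in A$. These collections are disjoint for distinct $v\notin A$. So the $y_v$ are independent.

Each $y_v$ has the form $\sum_it_i\chi_i$, where the $\chi_i$ are independent and symmetric with $\mathbb P(|\chi_i|>x)\le C/x^2$. Every nonzero coefficient satisfies $|t_i|\ge\lambda^{-d^2}$. Truncate each summand at $B$ and use symmetry. This gives
$$\mathbb E[\operatorname{cl}(y_v)^2]\le\sum_i\mathbb E\min\{t_i^2\chi_i^2,B^2\}\le C\ln\!\big(B\lambda^{d^2}\big)\sum_it_i^2\le Cd^4\lambda^4aL,$$
where the last step is Lemma 3(3). Hence $\sum_{v\notin A}\mathbb E[\operatorname{cl}(y_v)^2]\le CaB^2$.

The variables $\operatorname{cl}(y_v)$ are independent, centered and bounded by $B$. By Bernstein's inequality, except with probability $5r^{-10a}$,
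$$\sum_{v\notin A}\operatorname{cl}(y_v)^2\le CaB^2L\qquad\text{and}\qquad\Big|\sum_{v\notin A}\gamma_v^\pm\operatorname{cl}(y_v)\Big|\le CaBL .$$
By a union bound, these hold for all patterns at once, except with probability $\sum_{a\ge1}5r^{-8a}\le r^{-4}$. They imply
$$\sum_{v\notin A}\gamma_v^\pm x_v^\pm\le CaBL\qquad\text{and}\qquad\sum_{v\notin A}(x_v^\pm)^2\le CaB^2L .$$
For $C_2\ge1002$ we have $|\eta x_v^\pm|\le1$, so $e^{\eta x}-1\le\eta x+\eta^2x^2$ for each credit $x$. The sum in the statement is thus at most $Ca(\eta BL+\eta^2B^2L)$. This is at most $a/3$ when $C_2$ is large. ∎

### A.3 Theorem 1

**Proof.** Let $G=(\ln M)/\eta$, so that $G\ge1002B$. If $M>r$ or $G>H$, the claimed bound exceeds $1/2$ for a suitable implied constant, and one party can simply announce a random bit. So assume $M\le r$ and $G\le H$. Then $B\le\sqrt r$ and $n\le H^2$.

Steps 1–3 assume an ideal dealer and a fail-stop adversary. To leave room for rounding, they use Proposition 1 only with $r^{-3}$ in place of $r^{-4}$ and $a/2$ in place of $a/3$.

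*Step 1: the accounts stay bounded.* We always have $U_i^++U_i^-\ge0$, so $w_i\ge2$. A step is run only when $\sum_ik_i\le M$, and then every $U_i^\pm\le G$. One step adds at most $1002B\le G$. Hence $|U_i^\pm|\le2G$ at all times.

For a seat $v$ of party $i$, take $\gamma_v^\pm=e^{\eta U_i^\pm}/k_i\in[0,1]$. These weights are fixed before the step. If $i$ has no seat in $A$, then by convexity its new wealth is at most
$$w_i+\sum_\pm\ \sum_{v\text{ a seat of }i}\gamma_v^\pm\big(e^{\eta x_v^\pm}-1\big).$$
On the event of Proposition 1(3), these increases total at most $a/2$. The owners of the seats in $A$ are removed, and they held wealth at least $a/2$. Removing other parties only lowers the total.

So, except with probability $r^{-2}$, total wealth never exceeds its initial value $2n$. In that case the protocol never stops because $\sum_ik_i>M$.

*Step 2: the mean position is small.* Fix an honest party and write $U^\pm$ for its accounts. Apply Proposition 1(2) to each of its seats, giving all other seats to the adversary, and average. This shows that every increment of $U^\pm\mp S$ has conditional mean at least $-r^{-3}$. There are at most $r$ steps, so the final position satisfies
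$$|\mathbb ES|\le2G+1. \tag{3}$$

*Step 3: the walk stops in time.* Since $|S|\le H+B$, the process $Y=U^+-S+H+3G$ stays in $[0,8H]$. Condition on the history before a step. Then
$$\mathbb E[\Delta(Y^2)]\ge\mathbb E[(\Delta Y)^2]-16Hr^{-3}.$$
If nobody aborts, then $\Delta Y=-\operatorname{cl}(X)$. Also $\mathbb P(|X|\ge1.01)>0.31$. Hence
$$\mathbb E[\Delta(Y^2)]\ge0.3-\mathbb P(\text{someone aborts in this step}).$$
At most $n$ steps contain an abort. So, from any history, the expected number of further steps is at most $(64H^2+n)/0.3\le250H^2$. By Markov's inequality, each block of $500H^2$ steps ends the protocol with conditional probability at least $1/2$. The protocol therefore exhausts its $T$ steps without stopping with probability at most $1/r$.

Let $O=\pm1$ be the output. Except with probability $2/r$, the walk ends with $|S|\ge H$, and then $|S-HO|\le B$. Otherwise $|S-HO|\le H$. With (3), this gives
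$$|\mathbb EO|\le\frac{2G+1+B}{H}+\frac2r=O\Big(d^{5/2}\lambda^2L^3\sqrt{n/r}\Big).$$
Finally, $\lambda^2\le16n^{1/d}$.

*Step 4: implementation.* We have $|\mathcal S|\le(Md+1)^d$, so the dealer distributes polynomially many numbers. It rounds each of them symmetrically to polynomially many bits and secret-shares by XOR. These rounded values can be sampled efficiently with negligible statistical error.

The adversary's view remains a function of the variables used in Sections A.1 and A.2. The outcome and the credits are Lipschitz in the dealt numbers, with constants of polynomial bit length. So their rounding errors can be made smaller than $2^{-\kappa}r^{-10}$, and the credits remain exactly zero when $a=0$. The slack reserved above absorbs these errors.

The dealer also generates a fresh signature key, gives everyone the verification key, and signs each seat's message for each round, labelled by seat and round. A missing or wrongly signed message counts as silence. Except with negligible probability, an efficient adversary is then fail-stop.

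The dealer takes no private inputs and depends only on the public seat allocation. We replace each call by the protocol of Assumption 1. By sequential composition (Canetti, 2000), this changes the output distribution negligibly. Each step takes $R_0+d+3$ rounds, for a total of at most $r$.

Honest parties agree because the output is a function of public data. When everyone is honest, $S$ is symmetric and equals zero with negligible probability, so the output is uniform up to negligible error. ∎

### A.4 Proposition 2

**Proof.** Write outputs as $\pm1$. We ignore the negligible probability of disagreement.

*Step 1: random aborts.* Under a reference law $\mathbb P$, the parties' random tapes $\omega$ are uniform. Party $j$ is silent from round $\tau_j$ on. The $\tau_j$ are independent, equal to $\infty$ with probability $1/2$, and equal to each of $1,\dots,r+1$ with probability $q=1/(2(r+1))$.

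Let $F$ be the output of the first party with $\tau_j=\infty$, or $0$ if there is none. Put $w=1+F/2\in[\frac12,\frac32]$. Let $\mathcal H_t$ be generated by $\omega$ and the aborts in rounds up to $t$, and let $m_t=\mathbb E[w\mid\mathcal H_t]$. For $0\le t\le r$, on the event $\{\tau_h>t\}$, define
$$m'_{t,h}=\mathbb E[w\mid\mathcal H_t,\tau_h=t+1],\qquad m''_{t,h}=\mathbb E[w\mid\mathcal H_t,\tau_h=\infty].$$

Given $\mathcal H_t$, the remaining $\tau_h$ are independent. Apply Bessel's inequality to the centered indicators of $\{\tau_h=t+1\}$, and then to those of $\{\tau_h=\infty\}$:
$$q\sum_{h:\tau_h>t}(m'_{t,h}-m_t)^2\le\operatorname{Var}(m_{t+1}\mid\mathcal H_t),\qquad \tfrac12\sum_{h:\tau_h>t}(m''_{t,h}-m_t)^2\le\tfrac14 .$$
The expected conditional variances sum over $t$ to at most $1/4$. Hence
$$\sum_h\sum_t\mathbb E\big[\mathbf 1\{\tau_h>t\}(m'_{t,h}-m''_{t,h})^2\big]\le2(r+1).$$
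So for some $h$, writing $\mathbb P_h=\mathbb P(\cdot\mid\tau_h=\infty)$,
$$\sum_{t=0}^r\mathbb E_h(m'_{t,h}-m''_{t,h})^2\le4(r+1)/n. \tag{4}$$

Let $O$ be the output of $h$. The law $\mathbb P_h$ is itself an efficient attack, so we may assume $|\mathbb E_hO|<1/10$.

*Step 2: two tilted laws.* View $\mathbb P_h$ as drawing $\omega$ at stage 0 and the round-$t$ aborts at stage $t$. Let $\mathbb P'$ reweight the conditional law of each stage $t$ in proportion to $m'_{t,h}$. Let $\mathbb P''$ do the same with $m''_{t,h}$.

The process $m''_{t,h}$ is a $\mathbb P_h$-martingale ending at $1+O/2$. So $\mathbb P''$ has density proportional to $1+O/2$, and
$$\mathbb E''O=\frac{\mathbb E_hO+1/2}{1+\mathbb E_hO/2}\ge0.4 .$$

All weights lie in $[\frac12,\frac32]$. Thus the conditional relative entropy at stage $t$ is at most $C$ times the conditional $\mathbb P_h$-mean of $(m'_{t,h}-m''_{t,h})^2$. Moreover $d\mathbb P''/d\mathbb P_h\le3$. The chain rule and (4) give $\mathrm{KL}(\mathbb P''\|\mathbb P')\le Cr/n$. For small $c_0$, Pinsker's inequality puts the two laws within total variation distance $1/10$. Hence $\mathbb E'O\ge0.2$.

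*Step 3: the attack.* An adversary that corrupts everyone except $h$ can realize $\mathbb P'$. At stage 0 it chooses the corrupted tapes. This leaves $h$'s tape uniform, because $m'_{0,h}$ does not depend on that tape. At stage $t\ge1$ it first hears $h$'s round-$t$ messages.

At each stage it draws a candidate from $\mathbb P_h$ and simulates a random continuation in which $\tau_h=t+1$. This needs no further message from $h$. It accepts the candidate with probability $2w/3\ge1/3$, and otherwise tries again. The accepted candidate has the law reweighted by $m'_{t,h}$, and $\kappa$ attempts per stage suffice up to negligible error. The resulting bias is at least $1/10$, up to negligible error. ∎
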